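\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\U{\mathcal{U}}
\def\ZZ{\mathcal{Z}}
\def\s{\underline{s}}
\def\rr{\underline{r}}
\def\uu{\underline{u}}
\def\vv{\underline{v}}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{defn}{Definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\newtheorem*{question}{Question}

\begin{document}

\title{An inaccessible repelling fixed point of an error function}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the Douady--Hubbard landing theorem fails for transcendental entire functions whose singular values do not escape. The maps $b+a\int_0^z e^{t^2}dt$ have order two and just two singular values. We find such maps for which both singular values are recurrent, and yet there is a repelling fixed point at which no dynamic ray lands; in fact no curve of escaping points ends there. This answers questions of Mihaljevi\'c-Brandt and of Benini and Rempe in the negative. The proof codes rays by rotations of the circle, and moves each singular value in turn to the edge of a gap created by the other.
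\end{abstract}

\section{Introduction}

The {\it escaping set} of a transcendental entire function $f$ is
$$I(f)=\{z\in\C : f^n(z)\to\infty\}.$$
The {\it singular values} of $f$ are its critical values, its finite asymptotic values and the limit points of these. The closure of the union of their orbits is the {\it postsingular set}. The functions whose singular values form a bounded set make up the Eremenko--Lyubich class $\mathcal B$. When $f\in\mathcal B$ has finite order, $I(f)$ consists of curves \cite{RRRS}. These {\it dynamic rays} take the place of the external rays of a polynomial.\\

The Douady--Hubbard landing theorem concerns a polynomial none of whose critical values escapes. It says that every periodic ray lands, and conversely that every repelling or parabolic periodic point is the landing point of a periodic ray (see \cite{ELv,H}). Puzzles, and much of the combinatorial theory of polynomials, rest on the converse half, which is our subject here.

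For entire functions this half was proved by Mihaljevi\'c-Brandt \cite{MB} for geometrically finite maps of finite order, and by Benini and Lyubich \cite{BLyu} for exponential maps with bounded singular orbit. Benini and Rempe \cite{BR} proved it for all maps of finite order with bounded postsingular set, together with a version for infinite order. Without boundedness there are bounds on the number of exceptions. Rempe \cite{R1} showed that an exponential map with non-escaping singular value has at most one cycle at which no periodic ray lands. Assuming that periodic rays exist and land, Benini and Fagella \cite{BF} bounded the number of such repelling cycles, which they call {\it rationally invisible}, by the number of singular orbits.

Exceptions do occur when a singular value escapes \cite{SZ2}. But an orbit of a transcendental map can be unbounded without escaping, so these results leave open the exact analogue of the polynomial theorem.

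\begin{question}[Mihaljevi\'c-Brandt \cite{MB}]
Let $f\in\mathcal B$ have finite order, and suppose that no singular value of $f$ escapes. Must each repelling or parabolic periodic point be the landing point of a periodic ray?
\end{question}

Benini and Rempe ask more generally whether a version of their theorem holds for $f\in\mathcal B$ with non-escaping singular orbits (see the introduction and the final appendix of \cite{BR}). We show that the answer is no, already in the family of {\it error functions}
$$f_\lambda(z)=\frac{u+v}{2}+\frac{u-v}{2i}\,E(z),\qquad E(z)=\frac{2}{\sqrt\pi}\int_0^z e^{t^2}dt,\qquad \lambda=(u,v),\ u\ne v.$$
These maps have order two and no critical points. Their only singular values are the asymptotic values $u$ and $v$. We say that a point $\alpha$ is {\it accessible from $I(f)$} if there is a curve $\gamma:(0,1]\to I(f)$ with $\gamma(t)\to\alpha$ as $t\to0$.

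\begin{thm}\label{main}
There is an error function $f=f_\lambda$ such that:

(i) each of the two singular values is an accumulation point of the orbit of the other, so that neither escapes;

(ii) every periodic point of $f$ is repelling, and the Julia set of $f$ is $\C$;

(iii) $f$ has a fixed point which is not accessible from $I(f)$.
\end{thm}

\begin{cor}
The Question has a negative answer, even for functions with two singular values, and even if rays which are not periodic are allowed.
\end{cor}

The examples are typical points of a perfect set of parameters, and the inaccessible point can be as strongly repelling as we please. For large $T$, every map with parameter in the bidisc
$$\U=\{(u,v):|u+T|<1,\ |v-T|<1\}$$
has a fixed point $\alpha=\alpha_\lambda$ near $0$ whose multiplier has modulus greater than $T$.

\begin{thm}\label{generic}
For every sufficiently large $T$ there is a non-empty relatively closed set $\ZZ\subset\U$, without isolated points, such that Theorem \ref{main} holds for all $\lambda$ in a residual subset of $\ZZ$, with $\alpha_\lambda$ as the inaccessible point.
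\end{thm}

Our starting point is the argument by which Bullett and Lomonaco \cite{BL} rule out irrational limbs of the modular Mandelbrot set, on the way to their Yoccoz inequality. The dynamics preserves the cyclic order of the curves landing at a repelling fixed point, so their symbol sequences are itineraries of a rotation of the circle (compare \cite{BS}). For an irrational rotation these sequences form a Cantor set with a gap whose two ends have the same image. That cannot happen near a point where the map is injective, and so the rotation number is rational.

We use the same coding, and the same gaps, in the opposite direction. We place $u$ and $v$ on rays coded by a rotation (Sections \ref{codes} and \ref{marked}). Each asymptotic value then creates gaps in the plane, bounded by rays which run from infinity back to infinity. For an irrational angle, preimages of a gap created by $v$ accumulate at $u$. An arbitrarily small perturbation therefore puts $u$ on the returning part of one of these rays. The rotational pattern survives, but the orbit of $u$ now comes back close to $v$ before it escapes (Proposition \ref{jump}, Section \ref{moving}). The two singular values can take turns, and in the limit neither escapes. Between turns we perturb to rational angles, at which every ray that might lead to $\alpha$ is diverted to infinity (Proposition \ref{barrier}, Section \ref{barriers}).\\

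\noindent\textbf{Related constructions.}
Our construction of rays, and the partition of the plane by preimages of a ray through a singular value, follow the work of Schleicher and Zimmer on exponential maps \cite{SZ1,SZ2}. A ray passing close to an asymptotic value has preimages which double back. This is the mechanism behind the non-landing rays of Devaney and Jarque \cite{DJ} and of Rempe \cite{R2}, where the map is fixed. The new step here is to move a second singular value onto the part which doubles back. Lemma \ref{paths} is in the spirit of the description of path components of escaping sets in \cite{FRS}.

\section{Preliminaries: rays for $f_\lambda$}\label{prelim}

Throughout, $T$ is a large constant, $\lambda\in\U$, and $f=f_\lambda=b+aE$, where $|b|<1$ and $|a-iT|<1$. In this section the implied constants are absolute. By Rouch\'e's theorem $f$ has exactly one fixed point $\alpha$ in the disc $|z|<1/2$. It depends holomorphically on $\lambda$, it satisfies $\alpha=O(1/T)$, and $|f'(\alpha)|=|2ae^{\alpha^2}|/\sqrt\pi>T$.

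Conjugation by $z\mapsto -z$ takes $f_{(u,v)}$ to $f_{(-v,-u)}$. This {\it symmetry} preserves $\U$, and exchanges left with right and the role of $u$ with that of $v$.

We shall use three known results.

\begin{enumerate}
\item[(A)] If an entire function has finitely many singular values, every component of its Fatou set is eventually mapped into an attracting basin, a parabolic basin or a Siegel disc \cite{ELy}.
\item[(B)] If $f\in\mathcal B$ has finite order and $z\in I(f)$, then for all large $m$ there is an arc $\gamma_m$ from $f^m(z)$ to $\infty$, with $f(\gamma_m)=\gamma_{m+1}$ and $\min_{\gamma_m}|\cdot|\to\infty$ (\cite{RRRS}; see \cite{BR}, Section 1, for this formulation).
\item[(C)] (Rouch\'e's theorem in two variables.) Let holomorphic maps $G_j$, with values in $\C^2$, converge uniformly on a closed ball in $\C^2$ to a map which vanishes at the centre and nowhere else. Then for large $j$ the map $G_j$ has zeros in the ball, these are isolated, and they tend to the centre.
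\end{enumerate}

\subsection{Behaviour at infinity}

By the classical asymptotic expansion of the error function, for large $|z|$ we have
$$f(z)-u=a\,e^{\Psi_u(z)}\ \ \text{if } |\arg z-\tfrac\pi2|\le\tfrac{2\pi}3,\qquad
f(z)-v=a\,e^{\Psi_v(z)}\ \ \text{if } |\arg z+\tfrac\pi2|\le\tfrac{2\pi}3.$$
Here $\Psi_u$ and $\Psi_v$ are holomorphic, are independent of $\lambda$, and both satisfy
\begin{equation}\label{asymp}
\Psi(z)=z^2-\log(\sqrt\pi z)+O(z^{-2}),\qquad \Psi'(z)=2z\,(1+O(z^{-2})).
\end{equation}
Suppose that $f$ has a finite limit along a curve tending to $\infty$. The curve eventually avoids the real axis. If it ends in the upper half-plane the limit must be $u$, since otherwise $\Psi_u$ would converge along it. If it ends in the lower half-plane the limit is $v$. Thus $f^n$ is a local homeomorphism everywhere, and is a covering over the complement of the finite set
$$\{f^k(u),f^k(v):0\le k<n\}.$$

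By (\ref{asymp}), $\Psi_v$ has an inverse branch asymptotic to $\sqrt\zeta$ on the far part of the sector $|\arg\zeta|\le\pi/4$. It also has one asymptotic to $-i\sqrt{-\zeta}$ on the far part of the opposite sector. Using the first of these and the principal logarithm, define a branch of $f^{-1}$ by
$$\varphi_R(w)=\Psi_v^{-1}\Big(\log\frac{w-v}{a}\Big)\quad\text{on}\quad \Sigma_R=\{|w|>T^2,\ |\arg w-\tfrac\pi2|<\tfrac{3\pi}4\}.$$
If $z=x+iy=\varphi_R(w)$, then $x$ is large and positive, and
\begin{equation}\label{branch}
\begin{gathered}
x^2=\log|w/T|+O(\log x),\qquad 2xy=\arg w-\frac\pi2+O(x^{-2}+T^{-1}),\\
\varphi_R'(w)=\frac{1+O(x^{-2})}{2zw}.
\end{gathered}
\end{equation}
The symmetry gives a second branch $\varphi_L$ on $\Sigma_L=-\Sigma_R$, with values near the negative real axis. Each of $\Sigma_R,\Sigma_L$ contains both ends of the real axis.

Put $\epsilon_R=1$, $\epsilon_L=-1$ and $F(t)=te^{t^2}$. The map $F$ is a diffeomorphism of $(0,\infty)$, all of whose orbits tend to $\infty$. For $X\in\{R,L\}$ and $t\ge T/2$, (\ref{branch}) gives
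\begin{equation}\label{model}
\varphi_X(w)=\epsilon_Xt+O\Big(\frac{\log t}{t}\Big)\quad\text{if } w\in\Sigma_X \text{ and } \tfrac12F(t)\le|w|\le2F(t).
\end{equation}

\subsection{Tails and their order}

An {\it address} is a sequence $\s=s_0s_1\ldots$ of letters $R$ and $L$. Addresses carry the product topology, and $\sigma$ denotes the shift.

\begin{lemma}\label{tails}
For every address $\s$ and every $t\ge T/2$ the limit
$$g_{\s}(t)=\lim_{k\to\infty}\varphi_{s_0}\circ\cdots\circ\varphi_{s_{k-1}}\big(\epsilon_{s_k}F^k(t)\big)$$
exists. It satisfies $g_{\s}(t)=\varphi_{s_0}(g_{\sigma\s}(F(t)))$, and
$$g_{\s}(t)=\epsilon_{s_0}t+O(t^{-1}\log t),\qquad g_{\s}'(t)=\epsilon_{s_0}+O(t^{-2}\log t).$$
Both $g$ and $g'$ are continuous in $(\s,t,\lambda)$ and holomorphic in $\lambda$.
\end{lemma}

{\bf Proof}

By (\ref{branch}) and (\ref{model}), $\varphi_X$ maps the unit discs about $\pm F(t)$ into the unit disc about $\epsilon_Xt$, with derivative less than $1/2$. This gives uniform convergence, the functional equation and the estimate for $g_{\s}$.

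Write $t_j=F^j(t)$. The derivative of the $k$th approximation is $\epsilon_{s_k}$ times the product of the factors $\varphi_{s_j}'(z_{j+1})F'(t_j)$, $0\le j<k$, where $z_j=\epsilon_{s_j}t_j+O(t_j^{-1}\log t_j)$. Since $F'(t)=(2t+1/t)F(t)$, the $j$th factor is $\epsilon_{s_j}\epsilon_{s_{j+1}}(1+O(t_j^{-2}\log t_j))$. Hence the derivatives also converge locally uniformly, with the stated estimate. \qed\\

We call the curve $g_{\s}$ the {\it tail} of address $\s$, and we call $t$ the {\it potential}. Each tail is a graph over a real half-line. Different tails are disjoint, because the address records the signs of the real parts along the orbit. We order addresses linearly by the anticlockwise order of their tails, starting from $-i\infty$: first the right-hand tails from bottom to top, then the left-hand tails from top to bottom.

If $\rr<\s$ have the same first letter, the {\it channel} between them is the union of the closed vertical segments which join their tails in $|\re z|\ge T$.

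\begin{lemma}\label{order}
(i) Addresses beginning $RR$, $RL$, $LL$, $LR$ occur in that order. If $\rr$ and $\s$ have the same first two letters, then $\rr<\s$ if and only if $\sigma\rr<\sigma\s$.

(ii) Let $z$ lie in the channel between $\rr$ and $\s$, whose first letter is $X$. Then $|f(z)|>e^{|z|^2/2}$, the point $f(z)$ lies in the part of $\Sigma_X$ between the tails $\sigma\rr$ and $\sigma\s$, and $z=\varphi_X(f(z))$.

(iii) If every point of an orbit lies in a channel, the orbit starts on a tail.
\end{lemma}

{\bf Proof}

By symmetry we need only consider the right-hand side. Fix $x\ge T$ and let $z=x+iy$ move up the segment $|2xy|\le 2\pi/3$. By (\ref{asymp}) we have $f(z)\in\Sigma_R$, $|f(z)|>e^{|z|^2/2}$ and $z=\varphi_R(f(z))$. Moreover $\frac{d}{dy}\log f(z)=2ix(1+O(x^{-2}))$. So $f(z)$ travels anticlockwise, almost along a circle, from argument about $-\pi/6$ to about $7\pi/6$. It crosses every tail exactly once, in increasing order, and it crosses the tail $\s$ when $z$ is on the tail $R\s$. This proves (i) and (ii).

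For (iii), let $s_k$ record the side on which the $k$th point $z_k$ of the orbit lies. Then $z_k$ is within distance $1$ of the tail $\sigma^k\s$. Apply $\varphi_{s_{k-1}},\ldots,\varphi_{s_0}$ in turn to $z_k$ and to a nearest point of that tail. Each step at least halves their distance, and the potentials stay above $T/2$ by (\ref{branch}). So $z_0$ is within $2^{-k}$ of the tail $\s$, which is closed. \qed

\subsection{Rays}

We extend $g_{\s}$ to lower potentials by lifting. Let $\tau>0$ and choose $n$ with $F^n(\tau)>T/2$. Suppose that the curve $g_{\sigma^n\s}\circ F^n$ on $[\tau,\infty)$ has a lift under $f^n$ which agrees with $g_{\s}$ for large $t$. This lift is unique and independent of $n$, and we again call it $g_{\s}$. The maximal such extension is the {\it ray} of address $\s$. It consists of escaping points, and $f(g_{\s}(t))=g_{\sigma\s}(F(t))$. We write $g^\lambda_{\s}$ when the parameter needs to be displayed.

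\begin{lemma}\label{rays}
(i) The set of $(\s,t,\lambda)$ at which $g$ is defined is open. On this set $g$ and $g'$ are continuous, they are holomorphic in $\lambda$, and $g'\neq0$.

(ii) Rays are injective curves, and different rays are disjoint.
\end{lemma}

{\bf Proof}

Since $f^n$ has no critical points, (i) follows from Lemma \ref{tails} and the implicit function theorem, applied along a compact arc. If $g_{\rr}(t)=g_{\s}(t')$, then a high iterate of this point lies on a tail, and comparing potentials gives $t=t'$. On $[t,\infty)$ the two rays are lifts of the same curve through the same point, so they coincide and $\rr=\s$. \qed

\section{Rotation codes}\label{codes}

A {\it type} is a pair $(\theta,\xi)$ with $0<\theta<\min(\xi,1-\xi)$. Given a type, the {\it code} $c(x)$ of a point $x$ of the circle $\R/\mathbb Z=[0,1)$ is the address whose $k$th letter is $R$ if $x+k\theta\in[0,\xi)$, and $L$ if $x+k\theta\in[\xi,1)$. The {\it singular addresses} of the type are
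$$\vv=c(\theta),\qquad \uu=c(\xi+\theta).$$
They begin with $R$ and $L$ respectively, and $c(0)=R\vv$, $c(\xi)=L\uu$. The symmetry replaces $(\theta,\xi)$ by $(\theta,1-\xi)$.

\begin{example}
For the type $(1/4,1/2)$ we have $\vv=\overline{RLLR}$ and $\uu=\overline{LRRL}$.
\end{example}

\begin{lemma}\label{monotone}
(i) The map $c$ is non-decreasing on $[0,1)$, and it is strictly increasing if $\theta$ is irrational.

(ii) If $\theta_j\downarrow\theta$ and $|\xi_j-\xi|<\theta_j-\theta$, then the singular addresses of $(\theta_j,\xi_j)$ converge to those of $(\theta,\xi)$.
\end{lemma}

{\bf Proof}

(i) On the four intervals
\begin{equation}\label{four}
[0,\xi-\theta),\quad[\xi-\theta,\xi),\quad[\xi,1-\theta),\quad[1-\theta,1)
\end{equation}
the code begins $RR$, $RL$, $LL$, $LR$ respectively. On each of them the rotation is an increasing map into $[0,1)$. Monotonicity now follows from Lemma \ref{order}(i), by induction on the first place where two codes differ. If $\theta$ is irrational, some iterate of the rotation puts any two nearby points on opposite sides of $\xi$.

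(ii) Let $x_k$ be the fractional part of $(k+1)\theta$. The $k$th letter of $\vv$ is $L$ exactly when $x_k\ge\xi$, and that of $\uu$ is $R$ exactly when $x_k\ge1-\xi$. For fixed $k$ and large $j$, passing to $(\theta_j,\xi_j)$ increases $x_k$ by a small amount which exceeds $|\xi_j-\xi|$. This changes neither condition. \qed\\

We call an address {\it trapped} if each of its shifts lies strictly between $R\vv$ and $R\uu$, or strictly between $L\uu$ and $L\vv$.

\begin{lemma}\label{trapped}
If $\theta$ is rational, no address is trapped.
\end{lemma}

{\bf Proof}

Here $c$ is a right-continuous step function. A trapped address $\rr$ exceeds $c(0)$, so
$$\{x:c(x)<\rr\}=[0,p(\rr))\quad\text{for some } p(\rr)\in(0,1].$$
If $r_0=R$ then $p(\rr)\in(0,\xi]$. If $r_0=L$ then $\rr>c(\xi)$, so $p(\rr)\in(\xi,1]$.

We claim that $p(\sigma\rr)\equiv p(\rr)+\theta \pmod 1$. Let $J$ be the interval in (\ref{four}) on which codes begin $r_0r_1$, and let $J'$ be its image under the rotation. Then $p(\rr)\in\overline J$. According as $r_0r_1$ is $RR$, $RL$, $LL$ or $LR$, the interval $J'$ is
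$$[\theta,\xi),\quad[\xi,\xi+\theta),\quad[\xi+\theta,1)\quad\text{or}\quad[0,\theta),$$
and being trapped gives
$$\sigma\rr>c(\theta),\quad\sigma\rr<c(\xi+\theta),\quad\sigma\rr>c(\xi+\theta)\quad\text{or}\quad\sigma\rr<c(\theta).$$
Together with the first letter of $\sigma\rr$, this shows that $p(\sigma\rr)\in\overline{J'}$. For $x\in J$ we have $c(x)<\rr$ if and only if $c(x+\theta)<\sigma\rr$, and the claim follows.

Hence $r_k=R$ exactly when $p(\rr)+k\theta\in(0,\xi]$ modulo $1$. As $\theta$ is rational, this says that $\rr=c(p(\rr)-\delta)$ for small $\delta>0$. That contradicts the definition of $p(\rr)$. \qed

\section{Marked parameters}\label{marked}

A {\it pair of slits} for $f$ consists of disjoint arcs $\Gamma_u$ and $\Gamma_v$ from $u$ and $v$ to $\infty$ which avoid $\alpha$, and which eventually run along a left-hand tail and a right-hand tail respectively. Their complement $W$ is simply connected and contains no singular value. So there is a branch $h$ of $f^{-1}$ on $W$ with $h(\alpha)=\alpha$. Outside a large disc $W$ has two components, its {\it upper} and {\it lower ends}, which lie in $\Sigma_R$ and $\Sigma_L$ respectively.

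\begin{defn}
A pair of slits is {\rm standard} if $h=\varphi_R$ on the upper end and $h=\varphi_L$ on the lower end.
\end{defn}

\begin{defn}
A parameter $\lambda\in\U$ is {\rm marked} by the type $(\theta,\xi)$ if there are potentials $\tau_u,\tau_v>0$ such that:

(i) $\lambda$ is an isolated solution of the equations
\begin{equation}\label{system}
u=g^\lambda_{\uu}(\tau_u),\qquad v=g^\lambda_{\vv}(\tau_v);
\end{equation}

(ii) the slits $\Gamma_u=g_{\uu}[\tau_u,\infty)$ and $\Gamma_v=g_{\vv}[\tau_v,\infty)$ are standard.
\end{defn}

\begin{lemma}\label{existence}
Every type marks some parameter.
\end{lemma}

{\bf Proof}

Take $\tau_u=\tau_v=T$. By Lemma \ref{tails}, the right-hand sides of (\ref{system}) define a holomorphic map from $\U$ into a much smaller concentric bidisc. By Cauchy's estimate it has a unique fixed point.

For this parameter the slits lie in $\{|\re w|\ge T-1,\ |\im w|\le1\}$. They miss the almost vertical line $f(\R)=b+a\R$. They also miss the image of the segment from $0$ to $\alpha$, which has size $O(1)$. Hence $h(f(x))=x$ for all real $x$. Since $\varphi_R(f(x))=x$ for large positive $x$, and $\varphi_L(f(x))=x$ for large negative $x$, the slits are standard. \qed

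\begin{lemma}\label{stable}
Let $\lambda$ be marked by $(\theta,\xi)$.

(i) Suppose that $\lambda_j\to\lambda$, and that pairs of slits for $f_{\lambda_j}$ converge in the Euclidean Hausdorff distance to the slits of $\lambda$. Then they are standard for large $j$.

(ii) The parameter $\lambda$ is a limit of parameters marked by types with rational first entry.
\end{lemma}

{\bf Proof}

(i) Join $\alpha$ within $W$ to points $\pm iy_0$ far out in the two ends. These two paths, and the imaginary axis beyond $\pm iy_0$, are at positive distance from the slits. The continuation along them of the inverse branch fixing $\alpha$ depends continuously on the parameter, and so do the values $\varphi_R(iy_0)$ and $\varphi_L(-iy_0)$. Since $f$ is locally injective, the continuations still take these values for nearby parameters.

(ii) Take rational $\theta_j\downarrow\theta$, and let $\uu_j,\vv_j$ be the singular addresses of $(\theta_j,\xi)$. By Lemmas \ref{rays} and \ref{monotone}(ii) we can apply (C) to the system (\ref{system}) with these addresses and the same potentials. It has isolated solutions $\lambda_j\to\lambda$. The corresponding slits converge uniformly, by Lemmas \ref{tails} and \ref{rays}, and so (i) applies. \qed\\

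The next lemma produces the gaps. By symmetry it has a counterpart for $u$, with $+\pi/2$ in place of $-\pi/2$.

\begin{lemma}\label{walls}
Suppose that $\Gamma_u,\Gamma_v$ are standard, and that $\Gamma_v=g_{\rr}[\tau,\infty)$ for some address $\rr$. Let $X\in\{R,L\}$.

(i) The ray $\Lambda=g_{X\rr}$ is defined on $(F^{-1}(\tau),\infty)$. As the potential decreases to $F^{-1}(\tau)$, it tends to $\infty$, with argument tending to $-\pi/2$ and with eventually monotone modulus.

(ii) Let $V$ be the component of $\C\setminus\Lambda$ which contains the far part of the diagonal of the quadrant between the two ends of $\Lambda$. Then $\alpha\notin\overline V$.
\end{lemma}

{\bf Proof}

(i) The arc $\Gamma_v\setminus\{v\}$ contains no singular value, so it lifts, and the lift either converges to a preimage of $v$ or tends to $\infty$. Suppose that it converges. Then $\varphi_X$ continues to a single-valued branch of $f^{-1}$ on a neighbourhood $N$ of $\Gamma_v$. We may take $N$ disjoint from $\Gamma_u$, with $N\setminus\Gamma_v$ connected. This branch equals $h$ far out on one side of $\Gamma_v$, hence on all of $N\setminus\Gamma_v$. On the other side we obtain $\varphi_R=\varphi_L$, which is absurd.

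So the lift $z(\delta)$ of $g_{\rr}(\tau+\delta)$ tends to $\infty$ as $\delta\downarrow0$, necessarily in the lower half-plane. Since $g_{\rr}'(\tau)\ne0$,
$$\Psi_v(z(\delta))=\log\frac{g_{\rr}(\tau+\delta)-g_{\rr}(\tau)}{a}=\log\delta+O(1).$$
By (\ref{asymp}) this gives
\begin{equation}\label{end}
z(\delta)=-i\sqrt{\log(1/\delta)}\,(1+o(1)),\qquad \frac{d}{d\delta}\log z(\delta)=\frac{1+o(1)}{2\delta z(\delta)^2},
\end{equation}
which proves (i).

(ii) The set $h(W)$ is connected and contains $\alpha$. It misses $\Lambda$, because $f(\Lambda)\subset\Gamma_v$. It contains far points near both ends of the real axis, and hence points outside $\overline V$. \qed\\

We call $\Lambda$ a {\it wall} and $V$ its {\it gap}. A marked parameter has four walls, with addresses $R\vv$, $R\uu$, $L\uu$, $L\vv$, and four gaps, one for each quadrant. The gap of $R\vv=c(0)$ lies below the tail of that address.

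\section{Moving a singular value to the edge of a gap}\label{moving}

\begin{prop}\label{jump}
Let $\lambda$ be a marked parameter. Then there are marked parameters $\lambda_j=(u_j,v_j)\to\lambda$ and integers $N_j\to\infty$ such that
$$f_{\lambda_j}^{N_j+1}(u_j)-v_j\to0.$$
The same holds with the roles of $u$ and $v$ exchanged.
\end{prop}

{\bf Proof}

By symmetry it suffices to prove the first statement. Let $\lambda$ be marked by $(\theta,\xi)$, with potentials $\tau_u,\tau_v$. Take irrational $\theta_j\downarrow\theta$. Since orbits of an irrational rotation are dense, we can choose $N_j\ge j$ and $\xi_j$ with
$$\xi_j+\theta_j\equiv-N_j\theta_j \pmod 1,\qquad|\xi_j-\xi|<\theta_j-\theta.$$
Let $c_j$ be the code of the type $(\theta_j,\xi_j)$, and let $\uu_j,\vv_j$ be its singular addresses. These converge to $\uu,\vv$ by Lemma \ref{monotone}(ii). We have $\sigma^k\uu_j=c_j((k-N_j)\theta_j)$, and in particular
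$$\sigma^{N_j-1}\uu_j=LR\vv_j.$$
From now on $j$ is large, and we write $N=N_j$. We let $\mu$ range over a small closed ball $B$ about $\lambda$, in which $\lambda$ is the only solution of (\ref{system}).\\

{\it Step 1: a point on the returning end of the wall}\\

For $\rr$ near $\vv$, $\mu\in B$ and $0<\delta\le\delta_0$, define $y=y(\rr,\mu,\delta)$ near the negative imaginary axis by
$$\Psi_v(y)=\log\delta+\log\frac{g^\mu_{\rr}(\tau_v+\delta)-g^\mu_{\rr}(\tau_v)}{a\delta}.$$
The last quotient stays close to a non-zero constant, so it has a bounded continuous logarithm. We choose the branch for which $y(\vv,\lambda,\delta)$ lies on the wall $g^\lambda_{R\vv}$, as we may by Lemma \ref{walls}. Then $y$ is holomorphic in $\mu$, and it satisfies (\ref{end}) uniformly in $\rr$ and $\mu$. We take $\delta_0$ so small that $|y|$ is monotone in $\delta$.

Suppose that $\mu$ satisfies $v=g^\mu_{\rr}(\tau_v)$. Then $f_\mu(y)=g^\mu_{\rr}(\tau_v+\delta)$. If $(\rr,\mu)$ is close enough to $(\vv,\lambda)$, it follows that
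\begin{equation}\label{onwall}
y(\rr,\mu,\delta)=g^\mu_{R\rr}\big(F^{-1}(\tau_v+\delta)\big)\qquad(0<\delta\le\delta_0).
\end{equation}
Indeed this holds at $\delta_0$ by continuity and the local injectivity of $f$, and then for smaller $\delta$ by uniqueness of lifts.

Put $r_j=F^N(\tau_u)$, $\delta_j=\exp(-r_j^2)$ and $y_j(\mu)=y(\vv_j,\mu,\delta_j)$. By (\ref{end}), $y_j/r_j\to-i$ uniformly on $B$.\\

{\it Step 2: the new parameter}\\

The set
$$K_j=\{z:\ r_j/2\le|z|\le2r_j,\ -2\pi/3\le\arg z\le\pi/6\}\subset\Sigma_L$$
contains both $y_j$ and $g_{R\vv_j}(r_j)=f^N(g_{\uu_j}(\tau_u))$. Write $\uu_j=s_0s_1\ldots$, so that $s_{N-1}=L$, and fix $n$ with $F^n(\tau_u)>T/2$. By (\ref{model}), $\varphi_L(K_j)$ lies in the unit disc about $-F^{N-1}(\tau_u)$. So $\varphi_{s_n}\circ\cdots\circ\varphi_{s_{N-1}}$ maps $K_j$ to a set of diameter at most $2^{n+2-N}$ containing $f^n(g_{\uu_j}(\tau_u))$.

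Composing with the local inverse of the fixed iterate $f^n$, we obtain a branch $P_j^\mu$ of $f_\mu^{-N}$ on $K_j$, holomorphic in $\mu$. Its image contains $g^\mu_{\uu_j}(\tau_u)$, and the diameter of this image tends to $0$ uniformly on $B$. The system
\begin{equation}\label{newsystem}
u=P_j^\mu(y_j(\mu)),\qquad v=g^\mu_{\vv_j}(\tau_v),
\end{equation}
in the unknown $\mu=(u,v)$, therefore converges uniformly on $B$ to (\ref{system}). By (C) it has isolated solutions $\lambda_j=(u_j,v_j)\to\lambda$. For these,
$$f_{\lambda_j}^{N+1}(u_j)-v_j=g_{\vv_j}(\tau_v+\delta_j)-g_{\vv_j}(\tau_v)\to0.$$
It remains to prove that $\lambda_j$ is marked by $(\theta_j,\xi_j)$. For the rest of the proof we work in the plane of $f=f_{\lambda_j}$, and we put $\Gamma_v=g_{\vv_j}[\tau_v,\infty)$.\\

{\it Step 3: the closed gap contains no singular value of $f^N$}\\

By (\ref{onwall}), the ray $\Lambda=g_{R\vv_j}$ consists of its tail, a middle part bounded independently of $j$, and the end $y(\vv_j,\lambda_j,\delta)$, $0<\delta\le\delta_0$. The modulus is monotone on the tail and on this end. So the circle $|z|=|y_j|$ meets $\Lambda$ at just two points: $y_j$, and a point $p_j=g_{R\vv_j}(t_j)$ of the tail, where $t_j/r_j\to1$. Let $C_j\subset K_j$ be the shorter arc of the circle between them.

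Put $\tau_j=F^{-N}(t_j)$. Then $\tau_j\to\tau_u$, and $P_j(p_j)=g_{\uu_j}(\tau_j)$. The curve
$$\Gamma^*=P_j(C_j)\cup g_{\uu_j}[\tau_j,\infty)$$
runs from $u_j$ to $\infty$. It is an arc, since it is a lift of the arc $C_j\cup g_{R\vv_j}[t_j,\infty)$. The slits $\Gamma^*,\Gamma_v$ converge to those of $\lambda$, so they are standard by Lemma \ref{stable}(i). By Lemma \ref{walls}, $\Lambda$ is a wall, and its gap $V$ satisfies $\alpha\notin\overline V$. The arc $C_j$ is a crosscut of $V$.

We claim that
\begin{equation}\label{avoid}
f^k(\Gamma_v)\cap\overline V=\emptyset\ \ (k\ge0),\qquad f^k(\Gamma^*)\cap\overline V=\emptyset\ \ (0\le k<N).
\end{equation}
Near infinity these curves follow the tails of addresses $c_j((k+1)\theta_j)$ and $c_j((k-N)\theta_j)$. As $\theta_j$ is irrational, both addresses are strictly greater than $c_j(0)=R\vv_j$, by Lemma \ref{monotone}(i). So the curves end outside $\overline V$, and it is enough to show that they miss $\Lambda$.

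For $f^k(\Gamma_v)$, and for the part of $f^k(\Gamma^*)$ which comes from $g_{\uu_j}$, this holds because different rays are disjoint. Suppose that the remaining part $f^k(P_j(C_j))$ met $\Lambda$. Applying $f^{N-k}$, we would find that $C_j\subset\overline V$ meets $f^{N-k-1}(\Gamma_v)$, which we have just excluded. This proves (\ref{avoid}).

In particular none of the points $f^k(u_j)$, $f^k(v_j)$ with $0\le k<N$ lies in $\overline V$.\\

{\it Step 4: the new marking}\\

The arc $C_j$ and the part of $\Lambda$ between $p_j$ and $y_j$ bound a closed Jordan domain in $\overline V$. Let $A$ be the union of this domain with $g_{R\vv_j}[t_j,\infty)$. The set $A$ is contractible, and by Step 3 the map $f^N$ is a covering over it. So $A$ has a homeomorphic lift $A'$ containing $\Gamma^*$.

Lifting $\Lambda\cap A$ into $A'$ continues the ray $g_{\uu_j}$ until it reaches the point above $y_j$, which is $u_j$. Thus
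$$u_j=g_{\uu_j}(\tau'),\qquad\text{where }\tau'=F^{-N-1}(\tau_v+\delta_j).$$
Consider $\mu$ near $\lambda_j$ satisfying the second equation of (\ref{newsystem}). By (\ref{onwall}), the points $g^\mu_{\uu_j}(\tau')$ and $P_j^\mu(y_j(\mu))$ are nearby preimages of $y_j(\mu)$ under $f_\mu^N$, so they are equal. Hence $\lambda_j$ is an isolated solution of (\ref{system}), with addresses $\uu_j,\vv_j$ and potentials $\tau',\tau_v$.

Finally, $A'$ contains both $\Gamma^*$ and the new slit $\Gamma_u=g_{\uu_j}[\tau',\infty)$. It misses $\Gamma_v$ by (\ref{avoid}), and it misses $\alpha$ because $\alpha\notin\overline V$. Since $A'$ is a closed disc with one arc to $\infty$ attached, $\C\setminus(A'\cup\Gamma_v)$ is connected. The branches $h$ belonging to the pairs $\Gamma^*,\Gamma_v$ and $\Gamma_u,\Gamma_v$ agree near $\alpha$. They therefore agree on all of this set, and in particular on both ends. So the new slits are standard. \qed

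\section{Barriers}\label{barriers}

Let $\mathcal N$ be the set of $\lambda\in\U$ for which neither singular value escapes and the Julia set is $\C$. We first show that for these maps a curve of escaping points cannot cut across a bundle of rays.

\begin{lemma}\label{paths}
If $\lambda\in\mathcal N$, then every path $[0,1]\to I(f)$ meets only countably many of the rays $g_{\s}$.
\end{lemma}

{\bf Proof}

Call a path {\it rich} if some forward image of it meets uncountably many tails. A path meeting uncountably many rays is rich, and so are the forward images of a rich path, because $\sigma$ is two-to-one. We claim that every rich path has a subpath whose image under some $f^k$, $k\ge1$, is rich and lies in the disc $|z|<2T$. Repeating this gives nested subpaths, and a point in their intersection does not escape. So the claim implies the lemma.

After iterating, we may assume that the path meets uncountably many tails at points with $|\re z|>T+1$. Two different tails are then joined by a subpath of diameter less than $1$, and hence by a subpath lying in the channel between them. Apply $f$ until the two addresses have different first letters. By Lemma \ref{order}(ii) we obtain a path in $|z|>e^{T^2/2}$ which joins a right-hand tail to a left-hand tail, and which lies between them in $\Sigma_R$ or in $\Sigma_L$. By symmetry we assume the former.

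Along this path $\psi=\log(f-u)=z^2+O(\log|z|)$, by (\ref{asymp}). Thus $\re\psi$ is positive at the end points and negative on the imaginary axis. Where $\re\psi=0$, we have $\im\psi>\pi$ if $\re z>0$, and $\im\psi<-\pi$ if $\re z<0$. Starting from the right, take the first zero of $\re\psi$ in the left half-plane, and the last zero before it. Between these two, $\psi$ traces a path in the closed left half-plane, whose end points lie on the imaginary axis more than $2\pi$ apart. Such a path meets its translate by $2\pi i$. So $f$ maps some subpath to a loop in the disc $|w-u|\le1$ which winds once around $u$.

Let $G$ be the component of the complement of this loop which contains $u$; it is bounded. Since the Julia set is $\C$, Montel's theorem shows that some $f^m(G)$ meets a tail. Being open, it meets uncountably many. No singular value of $f^m$ escapes, so each of these tails, from the meeting point onwards, lifts to a curve from $G$ to $\infty$. Each such curve meets the loop, which is therefore rich. \qed\\

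For $n\ge1$, let $\mathcal X_n$ be the set of $\lambda\in\mathcal N$ for which there is a curve $\gamma:[0,\infty)\to\C$ from $\alpha$ to $\infty$ such that
$$\gamma(0,\infty)\subset I(f),\qquad |\gamma(t)|\le n\ \ (t\le1),\qquad |f^k(\gamma(t))|\ge2T\ \ (t\ge1,\ k\ge0).$$

\begin{prop}\label{barrier}
Let $\lambda$ be marked by a type $(\theta,\xi)$ with $\theta$ rational. Then $\lambda$ is not in the closure of $\mathcal X_n$ for any $n$.
\end{prop}

{\bf Proof}

Suppose that $\lambda_j\in\mathcal X_n$ and $\lambda_j\to\lambda$, and let $\gamma_j$ be the corresponding curves. Write $f=f_\lambda$.\\

{\it Step 1: a limit orbit meets a closed gap}\\

Consider the four gaps of $\lambda$. By Lemma \ref{walls}, a point $z$ of large modulus which lies outside their closures is of one of two kinds. Either its argument is close to $\pm\pi/2$, and then $|f(z)|<2T$ by (\ref{asymp}). Or it lies strictly inside the channel between $R\vv$ and $R\uu$, or that between $L\uu$ and $L\vv$. Fix $r>n$ such that this holds whenever $|z|\ge r$.

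Let $z_j$ be the first point of $\gamma_j$ of modulus $r$, and let $\beta_j$ be the part of $\gamma_j$ from $\alpha_{\lambda_j}$ to $z_j$. Passing to a subsequence, $z_j\to z$, where $|z|=r$ and $|f^k(z)|\ge2T$ for all $k$.

Suppose that the orbit of $z$ avoids the four closed gaps. Since $f$ increases the modulus in a channel, the whole orbit then lies strictly inside the two channels. By Lemma \ref{order}(iii), $z$ lies on a tail, and the address of this tail is trapped. This contradicts Lemma \ref{trapped}. So $w=f^k(z)$ lies in $\overline V$, for some $k$ and some gap $V$. Let $\Lambda=g_{\s}$ be the wall of $V$.

Suppose that $w\in\Lambda$. By symmetry we may assume that $f(w)\in\Gamma_v$. If $q$ is the denominator of $\theta$, then $f^{mq}(w)$ lies on the ray of address $c(0)=R\vv$ for all $m\ge1$. By increasing $k$, we may therefore assume in this case that $\s=R\vv$ and that $w$ lies far out on the tail of $\Lambda$.\\

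{\it Step 2: a loop which separates $w$ from $\alpha$}\\

Since $k$ is now fixed, all the paths $f_{\lambda_j}^k(\beta_j)$ lie in one closed disc $D$. Take a circle about $0$ which surrounds $D$, and which is so large that it meets $\Lambda$ in exactly two points. Let $g_{\s}(J)$ be the compact part of $\Lambda$ between them. Together with an arc of the circle, it bounds the part of $V$ inside the circle.

For $(\rr,\mu)$ near $(\s,\lambda)$, form a loop $\ell(\rr,\mu)$ from $g^\mu_{\rr}(J)$ and the same circular arc, joining their ends by short segments. This loop depends continuously on $(\rr,\mu)$, and it meets $D$ only along the ray $g^\mu_{\rr}$. Its winding number about $\alpha_\mu$ is zero, because $\alpha_\lambda\notin\overline V$.

We claim that for some $\rr$, as near to $\s$ as we wish, $\ell(\rr,\lambda)$ avoids $w$ and has non-zero winding number about it. If $w\in V$ we take $\rr=\s$.

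Otherwise $\s=c(0)$, which is periodic and begins $RR$. Changing its letter in place $mq+1$ to $L$, for large $m$, gives an address $\rr>\s$ close to $\s$. Fix a short vertical segment which runs down from $w$ into $V$ and meets $\ell(\s,\lambda)$ only at $w$. For large $m$ it misses $\ell(\rr,\lambda)$. Indeed, for potentials near that of $w$ the tail $\rr$ lies above the tail $\s$, and the rest of the loop is close to a compact set disjoint from the segment. The winding number about $w$ is therefore the same as that about the lower end of the segment, which is $\pm1$.\\

{\it Step 3: conclusion}\\

The conclusions of Step 2 persist under small changes of the address, the parameter and the point $w$. So for large $j$ there is a non-empty open set of addresses $\rr$ for which $\ell(\rr,\lambda_j)$ has different winding numbers about the two ends of $f_{\lambda_j}^k(\beta_j)$. This path lies in $D$, so it meets $g_{\rr}^{\lambda_j}$ for each of these uncountably many addresses.

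But apart from its initial point, which lies on no ray, the path is a countable union of compact paths in $I(f_{\lambda_j})$. This contradicts Lemma \ref{paths}. \qed

\section{The proof of Theorems \ref{main} and \ref{generic}}

Let $\ZZ$ be the closure in $\U$ of the set of marked parameters. It is non-empty by Lemma \ref{existence}. It is locally compact, so Baire's theorem applies to it. We show that each assertion of Theorem \ref{main} holds on a residual subset of $\ZZ$.\\

{\bf Proof of (i).} For each $n$, the set of $\lambda$ such that $|f^k(u)-v|<1/n$ for some $k\ge n$ is open. It meets $\ZZ$ in a dense subset, by Proposition \ref{jump}. The same is true with $u$ and $v$ exchanged, and (i) holds on the intersection of all these sets.\\

{\bf Proof of (ii).} For a marked parameter both singular values escape. The union $P$ of their orbits is then closed and discrete, and contains no periodic point. The map $f$ is a covering from $\C\setminus f^{-1}(P)$ onto the strictly larger domain $\C\setminus P$. It therefore strictly expands the hyperbolic metric of $\C\setminus P$, and all its periodic points are repelling.

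For each $m$ and $n$, consider the set of $\lambda$ for which $f^n$ has a non-repelling fixed point in $|z|\le m$. This set is closed and contains no marked parameter, so it is nowhere dense in $\ZZ$. Outside the union of these sets all periodic points are repelling, and then the Julia set is $\C$ by (A).\\

{\bf Proof of (iii).} By (i) and (ii), $\mathcal N\cap\ZZ$ is residual in $\ZZ$. Suppose that $\lambda\in\mathcal N$ and that a curve $\gamma:(0,1]\to I(f)$ tends to $\alpha$. By (B), for large $m$ we can join $f^m(\gamma(1))$ to $\infty$ by an arc of escaping points on which $|f^k|\ge2T$ for all $k\ge0$. Appending this arc to $f^m\circ\gamma$ shows that $\lambda\in\mathcal X_n$ for some $n$.

Parameters marked with rational $\theta$ are dense in $\ZZ$, by Lemma \ref{stable}(ii). None of them is in the closure of $\mathcal X_n$, by Proposition \ref{barrier}. So each $\mathcal X_n\cap\ZZ$ is nowhere dense in $\ZZ$, and $\alpha$ is inaccessible from $I(f)$ on a residual subset.\\

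An isolated point of $\ZZ$ would be marked and would also satisfy (i), which is impossible. This completes the proof of Theorem \ref{generic}, and with it that of Theorem \ref{main}. \qed

\begin{remark}
Two asymptotic values are essential to the construction. In the system (\ref{newsystem}), one equation keeps $v$ on its ray, so that the gap stays open, while the other moves $u$ to the edge of a preimage of that gap. With one singular value we could not impose both conditions. With a critical value in place of $v$, the wall would reach a critical point instead of returning to infinity. So our examples have no bearing on the exponential or cosine families. Nor do they concern the other half of the Douady--Hubbard theorem, the landing of periodic rays.
\end{remark}

\end{document}
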